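\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\newenvironment{altproof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

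\begin{document}

\title[The Brezis--Nirenberg problem below the threshold]{On the solvability of the Brezis--Nirenberg problem below the ground state threshold in three-dimensional domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the critical problem
$$
-\De u=\la u+u^5\ \hbox{ in }\Om,\quad u=0\ \hbox{ on }\pa\Om,
$$
in an arbitrary smooth bounded domain $\Om\subset\R^3$, in the range $0<\la<\la_*(\Om)$ where the Sobolev quotient has no minimizer. We prove that a nontrivial solution exists for all but finitely many $\la$ in this range. For these $\la$ there are infinitely many sign changing solutions whenever there is no positive one. Up to the finite exceptional set, this answers Brezis' first open problem in every domain. The solutions come from a min-max scheme with one positive and many negative bubbles. No symmetry, convexity or nondegeneracy is assumed.
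\end{abstract}

\maketitle

\section{Introduction and main result}\label{intro}

We deal with the problem
\begin{equation}\label{BN}
-\De u=\la u+u^5\ \hbox{in}\ \Om,\quad u=0\ \hbox{on}\ \pa\Om,
\end{equation}
where $\Om\subset\R^3$ is a smooth bounded domain and $\la>0$. Let $\la_1$ be the first Dirichlet eigenvalue and $S$ the best Sobolev constant. Let $\la_*$ be the largest $\la$ such that $\int|\nabla u|^2-\la u^2\ge S\|u\|_{L^6}^2$ on $H^1_0(\Om)$.

In \cite{BN} Brezis and Nirenberg showed that $0<\la_*<\la_1$ and that \eqref{BN} has a positive solution for $\la_*<\la<\la_1$. Druet \cite{Dr} characterized $\la_*$ through the Robin function. Below $\la_*$ positive solutions need not exist. There are none in the ball, where $\la_*=\la_1/4$, and none in a strictly star-shaped domain if $\la$ is small. Whether the ball carries any nontrivial solution in this range is the first of Brezis' open problems \cite{Br}. The difficulty is special to dimension three: for $N\ge4$ the analogous problem is solvable for every $\la>0$, see \cite{HLWW} and the references therein.

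Recently Sun, Wei and Yang \cite{SWY} found infinitely many solutions in the ball for every $\la>0$. They invert a crown solution of del Pino, Musso, Pacard and Pistoia \cite{DMPP} at one of its zeros and arrange many copies in a symmetric necklace. They also pose the problem of extending their result to strictly star-shaped domains. General domains, and a variational proof, are asked for in \cite[Open questions 1 and 2]{LVWW}. The further constructions for $\la<\la_*$ reported in \cite{HLWW,LVWW} concern cuboids, or small $\la$ in domains with some symmetry.

Symmetry plays the same role in neighbouring problems. Bartsch, D'Aprile and Pistoia \cite{BDP} obtained solutions of the almost critical problem in the ball with one positive and two negative bubbles. They point out that these have no global min-max description and are therefore hard to carry over to other domains. One positive bubble surrounded by a ring of negative ones is treated in \cite{PRV}, again in the ball, for $N\ge5$ and $\la\to0$.

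Here we show that configurations with one positive and \emph{many} negative bubbles do support a min-max scheme, in every domain and for fixed $\la$.

\begin{theorem}\label{main}
Let $\Om\subset\R^3$ be a smooth bounded domain. There is a finite set $\cE\subset(0,\la_*)$ such that the following holds for every $\la\in(0,\la_*)\setminus\cE$.

a) Problem \eqref{BN} has a nontrivial solution.

b) If \eqref{BN} has no positive solution, then it has infinitely many sign changing solutions $u_n$. They satisfy $\int_\Om(u_n^+)^6\,dx\to S^{3/2}$, so that $u_n^+$ concentrates as a single bubble.
\end{theorem}

\begin{remark}\label{rem:main}
a) Together with \cite{BN}, the theorem shows that in every smooth bounded domain \eqref{BN} has a nontrivial solution for all but finitely many $\la\in(0,\la_1)$. In star-shaped domains there is none for $\la\le0$, by Poho\v{z}aev's identity.

b) The set $\cE$ is defined in Lemma~\ref{finite} in terms of the Green's function. It consists of the values where the necessary condition of \cite{DL,KL} for the blow-up of positive solutions holds. It is empty for the ball, so we obtain a variational solution of Brezis' original problem for all $0<\la<\la_1/4$.

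c) We make no claim for $\la\in\cE\cup\{\la_*\}$ or $\la\ge\la_1$.
\end{remark}

The min-max level lies slightly above the energy of $m+1$ bubbles, with $m$ large. If compactness fails, the level is carried by a sign changing solution $Q$ on the sphere $S^3$. We prove that the negative bubbles of any such $Q$ are centred exactly on a great circle. This allows us to build an admissible family whose energy is maximal at $Q$. Sending a zero of $Q$ to infinity and transplanting the family to $\Om$ then lowers the maximum strictly, which is a contradiction.

The inversion at a zero is the idea of \cite{SWY}. That many bubbles of one sign force the energy down goes back to Bahri and Coron \cite{BC}. We also use Struwe's monotonicity argument \cite{St2}, and a varifold limit of the kind familiar from Ginzburg--Landau theory \cite{BBO}.

Section~\ref{setting} collects the facts on positive solutions that we need. In Section~\ref{existence} we set up the min-max and deduce Theorem~\ref{main} from two propositions. The first is proved in Section~\ref{profile}. Section~\ref{circle} contains the great circle theorem, and Section~\ref{families} proves the second proposition.

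\section{Setting of the problem}\label{setting}

After multiplying $u$ by a constant the equation reads $-\De u=\la u+\frac34u^5$. From now on integrals over $\Om$, $\R^3$ and $S^3\subset\R^4$ are taken with respect to $\frac3{16\pi}$ times the volume, and $|\cdot|_p$ is the corresponding $L^p$ norm. We write $u=u^+-u^-$ and set
$$
\|u\|^2=\frac43\int|\nabla u|^2,\qquad
J_\la(u)=\frac12\|u\|^2-\frac{2\la}3\int u^2-\frac16\int u^6 .
$$
Stereographic projection identifies $\cD:=\cD^{1,2}(\R^3)\supset H^1_0(\Om)$ with $H^1(S^3)$, and $J_0$ is conformally invariant. In both pictures $Gf(x)=\int f(y)|x-y|^{-1}$ satisfies $\langle Gf,u\rangle=\int fu$. On $S^3$ we have $G1=1$. We denote by $G_\la$ both the operator $\frac34(-\De-\la)^{-1}$ in $\Om$ and its kernel
$$
G_\la(x,y)=\frac{\cos(\sqrt\la|x-y|)}{|x-y|}-H_\la(x,y)
\asymp\frac1{|x-y|}\min\Big\{1,\frac{d(x)d(y)}{|x-y|^2}\Big\},
$$
where $d$ is the distance to the boundary. With $X:=\int_{S^3}1$ we have, for $0\le\la\le\la_*$,
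\begin{equation}\label{sob}
\|u\|^2-\frac{4\la}3\int u^2\ge X^{2/3}|u|_6^2,\qquad
\int fG_\la f\le X^{-2/3}|f|_{6/5}^2 .
\end{equation}
The same holds in $\cD$ with $\la=0$.

The \emph{bubbles} are the positive critical points of $J_0$, that is, the conformal images of the constant $1$ on $S^3$ \cite{CGS}. They have energy $X/3$ and form a nondegenerate critical manifold \cite{Rey}. The bubble with centre $z\in S^3$ and weight $q\le1$ is
$$
U_{q,z}(x)=q\big((1-q^4/16)|x-z|^2+q^4/4\big)^{-1/2}.
$$
Conformal dilations with fixed points $\pm z$ multiply $q$ by a constant. We recall from \cite{Ba} that
\begin{equation}\label{inter}
\langle U_{q,z},U_{q',z'}\rangle\asymp\frac{qq'}{|z-z'|+q^2+q'^2},
\end{equation}
and that the quotient of the two sides tends to $1$ if $q^2+q'^2=o(|z-z'|)$.

Let $Z\ne\emptyset$ be a discrete closed subset of a domain $D$. A positive solution $W$ of $-\De W=\la W$ in $D\setminus Z$ will be called \emph{balanced} if at every pole $z\in Z$
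$$
W(x)=c_z\frac{\cos(\sqrt\la|x-z|)}{|x-z|}+O(|x-z|^2),\qquad c_z>0 .
$$
We use the blow-up analysis of Li and Zhu \cite{LZ} (see also \cite{DL}) in the following local form.

\begin{proposition}\label{LZ}
Let $0\le\la_n\to\la_0$, and let $w_n>0$ solve $-\De w_n=\la_nw_n+\frac34w_n^5$ on open sets exhausting a domain $D\subset\R^3$. Along a subsequence, either $w_n$ is locally bounded, or there are $s_n\to0$ and a balanced function $W$ such that $w_n/s_n\to W$ in $C^2_{loc}$ away from the poles. In the second case, for each pole $z$ there are bubbles $U_n$, centred at local maxima $x_n\to z$, such that $w_n\le CU_n$ near $z$ and $w_n/U_n\to1$ uniformly on neighbourhoods shrinking to $z$.
\end{proposition}

Indeed, it is proved locally in \cite{LZ} that isolated blow-up points are simple, and the Poho\v{z}aev identities for dilations and translations give the expansion of $W$. Blow-up points cannot merge. Otherwise the doubling lemma \cite{PQS} selects an almost closest pair, and rescaling yields a balanced harmonic function on $\R^3$ with at least two poles, contrary to the maximum principle.

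Near the boundary we need two lemmas.

\begin{lemma}\label{half}
No balanced harmonic function $W$ on $\R^3_+$ satisfies one of the following conditions.
\begin{itemize}
\item[(i)] $W=0$ on $\pa\R^3_+$, and all poles have $x_3\ge\frac12$.
\item[(ii)] $W=0$ on $\pa\R^3_+\setminus\{0\}$, all poles lie in a cone $|x|\le Cx_3$, and $\pa_3W$ is square integrable on $\pa\R^3_+$ near $0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z_j$ be the poles, $d_j$ their heights, $\bar z_j$ their mirror images, and $G_+$ the Green's function. The Riesz representation reads $W=c_0x_3+\sum c_jG_+(\cdot,z_j)$ with $c_0\ge0$. In case (ii) the integrability of $(\pa_3W)^2$ excludes a Poisson kernel at $0$ and gives $\sum_{|z_j|<r}c_j^2/d_j^2<\infty$. The regular part of $W$ vanishes at $z_i$, and so does its image under $x\cdot\nabla+\frac12$. Thus
\begin{equation}\label{bal}
c_0d_i+\sum_{j\ne i}c_jG_+(z_i,z_j)=\frac{c_i}{2d_i},\qquad
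3c_0d_i+\sum_{j\ne i}c_j(|z_j|^2-|z_i|^2)k_{ij}=0,
\end{equation}
where $k_{ij}=|z_i-z_j|^{-3}-|z_i-\bar z_j|^{-3}>0$ and any boundary point may serve as origin. The first identity gives $G_+(z_i,z_j)^2\le1/(4d_id_j)$, hence $|z_i-z_j|\ge c(d_i+d_j)$.

Place the origin below $z_i$. By \eqref{bal} there is another pole with $|z_j|\le d_i$. Then $|z_i-z_j|^2\le2d_i(d_i-d_j)$, so $d_j\le(1-c)d_i$. By iteration there are poles of arbitrarily small height, which excludes (i).

In case (ii) it follows that some sphere $|x|=r$ has poles on both sides. Multiply the second identity by $c_i$ and sum over $|z_i|<r$. The terms with $|z_j|<r$ are bounded by $Cc_ic_jG_+(z_i,z_j)$. Hence they are absolutely summable, by the first identity, and they cancel by antisymmetry. What remains is positive, a contradiction.
\end{proof}

\begin{lemma}\label{bdry}
Let $D_n$ be uniformly smooth domains with $0\in\pa D_n$. Let $w_n>0$ solve the equation of Proposition~\ref{LZ} in $D_n\cap B_1$ and vanish on $\pa D_n\cap B_1$. Then $w_n$ is uniformly bounded in a fixed neighbourhood of $0$.
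\end{lemma}

\begin{proof}
Call $x$ bad if $d(x)^{1/2}w_n(x)\ge1$. The equation $-\De w=\frac34w^5$ has no positive solution in $\R^3_+$ which vanishes on the boundary \cite{GS}. Hence, if $w_n(x_n)\to\infty$ with $x_n\to0$, the doubling lemma produces bad points tending to $0$. Apply the doubling lemma to $1/d$ on the set of bad points, and rescale. We get a sequence on domains converging to $\R^3_+$, with a bad point of height $1$ and, on compact sets, none of height less than $\frac12$. By the first argument this sequence is bounded near each boundary point. Now Proposition~\ref{LZ} contradicts either \cite{GS} or Lemma~\ref{half}~(i).
\end{proof}

\begin{lemma}\label{finite}
Let $\cE$ be the set of $\la\in(0,\la_*)$ for which some finite sum $W=\sum c_jG_\la(\cdot,z_j)$ is balanced. Then $\cE$ is finite. If $\Om$ is a ball, then $\cE=\emptyset$.
\end{lemma}

\begin{proof}
As above, the poles satisfy
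\begin{equation}\label{sep}
G_\la(z_i,z_j)^2\le H_\la(z_i,z_i)H_\la(z_j,z_j).
\end{equation}
They stay away from $\pa\Om$, since otherwise rescaling at a pole nearest to $\pa\Om$ contradicts Lemma~\ref{half}~(i). So their number is bounded, and they range in compact sets of configurations.

Consider the matrix with diagonal entries $H_\la(z_i,z_i)$ and other entries $-G_\la(z_i,z_j)$. Its least eigenvalue $\mathsf e(\la,z)$ is simple and analytic, has a positive eigenvector, and satisfies $\pa_\la\mathsf e<0$. Balance implies $\mathsf e=0$ and $\nabla_z\mathsf e=0$. On the analytic set defined by these equations $\la$ is locally constant. Hence $\cE$ is finite.

In a ball centred at $0$, let $z$ be a pole of largest norm, and suppose $z\ne0$. Reflect across the plane through $z$ orthogonal to $z$. In the smaller cap, the reflection of $W$ minus $W$ is a positive supersolution which is regular at $z$. Hopf's lemma at $z$ contradicts balance. So $0$ is the only pole, which forces $\la=\la_1/4=\la_*$.
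\end{proof}

\section{The existence of the solutions}\label{existence}

It suffices to prove Theorem~\ref{main}~b). Thus from now on \emph{$\la\in(0,\la_*)\setminus\cE$ and \eqref{BN} has no positive solution}. We set
$$
m=2^n+1,\qquad\sigma=(m+1)X/3,\qquad\kappa=1/\log m,\qquad\rho=\kappa^{1/4}.
$$
Unless stated otherwise, constants are independent of $m$, and $o(1)$ refers to $m\to\infty$, uniformly in all indices and parameters. We pass to subsequences without mention.

We first construct a linking set. Let $\mathcal P$ be the set of unordered configurations
$$
\Big\{\sum_{i=1}^n4^{-i}\epsilon_i\,e_{\epsilon_1\dots\epsilon_{i-1}}:\ \epsilon\in\{\pm1\}^n\Big\}\subset\R^3,
$$
where the $2^n-1$ unit vectors $e_{\epsilon_1\dots\epsilon_{i-1}}$ are arbitrary. This closed manifold is familiar from the topology of configuration spaces \cite{Hu}. We view $S^3$ as the unit quaternions, and $\R^3$ as $S^3\setminus\{1\}$ by stereographic projection. The manifold $\cK=S^3\times\mathcal P$, of dimension $2m-1$, parametrizes the configurations $\{z_1,\dots,z_m\}=g\cdot(\{1\}\cup p)$.

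For small $\eta>0$ consider all functions $W$ obtained from
$$
1-\sum_{j=1}^mU_{q_j,z_j},\qquad\{z_j\}\in\cK,\quad q_j>0,\quad\sum q_j=\eta,
$$
by a translation and a dilation of $\R^3$. Let $\cL$ be the bundle over these parameters of all $\vp\in\cD$ with $\|\vp\|\le\rho_1$ which are orthogonal to the $m+1$ bubbles of $W$ and to their tangent spaces. We map $\cL$ to $\cD$ by $W+\vp$, and denote the image by $\cL$ as well. This map is Fredholm of index $-(2m+3)$. It is proper, because $\langle W+\vp,U\rangle$ is close to $\pm X$ for each bubble $U$ of $W$.

\begin{lemma}\label{link}
There are $c_1,\rho_1>0$, independent of $m$, such that for $\eta$ small (depending on $m$)
$$
J_0(W+\vp)\ge\sigma+c_1(\eta+\|\vp\|^2)\quad\hbox{on }\cL .
$$
The same inequality holds for $J_\la$ on $\cL\cap H^1_0(\Om)$.
\end{lemma}

\begin{proof}
In this proof $m$ is fixed and $\eta\to0$. We have $J_0(W)=\sigma+\eta+o(\eta)$ and $\|J_0'(W)\|=O(\eta)$. The bubbles decouple, so $J_0''(W)$ is coercive on the fibres, with asymptotically the constant of a single bubble \cite{Ba}. Likewise $\int W^4\vp^2\le C\|\vp\|^2$ with an absolute constant, so the Taylor remainder is at most $C\|\vp\|^3$. This proves the first claim.

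Since $J_\la$ is a proper convex combination of $J_0$ and $J_{\la_*}$, it remains to show that for $u=W+\vp\in H^1_0(\Om)$
\begin{equation}\label{star}
J_{\la_*}(u)\ge\sigma-o(\eta+\|\vp\|^2)-C\|\vp\|^4 .
\end{equation}
Undo the translation and the dilation. Take logarithmic cut-offs $\chi_j$, equal to $1$ on $B(z_j,\eta^{1/2})$ and supported in $B(z_j,\eta^{1/4})$, and $\chi_0$, such that $\sum_{j\ge0}\chi_j^2=1$ and $|\nabla\chi_j|_3\to0$. Outside the smaller balls $W\ge0$, hence $u^-\le|\vp|$ there. Put $X_0=\int(u^+)^6$ and $X_j=\int(\chi_ju^-)^6$ for $j\ge1$. Localizing the quadratic form and applying \eqref{sob} to each piece gives
$$
J_{\la_*}(u)\ge\sum_{j=0}^m\Big(\frac12X^{2/3}X_j^{1/3}-\frac16X_j\Big)-o(\|\vp\|^2)-C\|\vp\|^6 .
$$
The sum is at least $\sigma-C\sum(X_j-X)^2$. Taylor's formula and the orthogonality of $\vp$ to the bubbles give $\sum|X_j-X|\le O(\eta)+o(\|\vp\|)+C\|\vp\|^2$. This proves \eqref{star}.
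\end{proof}

Next we define families which link with $\cL$. Let $S^1=\{e^{i\theta}\}=S^3\cap\{x_3=x_4=0\}$. The data are angles $\theta_1^*<\dots<\theta_m^*<\theta_1^*+2\pi$ and numbers $a_j\ge0$ with $M=\sum a_j\in[1/m,1/3]$. Let $\cC$ be the $(2m+3)$-cell of all $\om=(\theta,\tau,b,\al)$ with
\begin{gather*}
\theta_1\le\dots\le\theta_m\le\theta_1+2\pi,\qquad\sum a_j(\theta_j-\theta_j^*)=0,\qquad\tau_0\le\tau\le3,\\
b\in\{0\}\times\R^2,\quad|b|\le b_0<1,\qquad|\al_j-1|\le\al_*\quad(0\le j\le m).
\end{gather*}
Here $\al_*$ is a small constant. Let $g_j$ be the distance from $e^{i\theta_j}$ to the nearest other point $e^{i\theta_l}$. Put $\bar a=\max a_j$ and, for $\eps>0$ smaller than all nonzero $a_j$,
$$
\hat a_j=\max\big\{a_j,\ \eps,\ \bar a\big(1-g_j/(\tau_0\eps)^2\big)\big\}.
$$
Thus colliding points get the same weight $\bar a$. Let $V_b$ be the bubble $\sqrt{1-|b|^2}/|x-b|$. Let $\Phi_b$ be the action of the conformal dilation with axis $b$ which sends $V_b$ to $1$. We set
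$$
\ga_0(\om)=\Phi_b\Big(\al_0V_b-\sum_{j=1}^m\al_jU_{\tau\hat a_j,e^{i\theta_j}}\Big).
$$

\begin{lemma}\label{odd}
Let $\eta$ be small depending on $m$, and let $\tau_0$ and $1-b_0$ be small depending on $m$ and $\eta$. Then $\ga_0(\pa\cC)$ misses $\cL$, $\ga_0(\cC)$ misses $\pa\cL$, and the mod $2$ intersection number of $\ga_0$ with $\cL$ is $1$.
\end{lemma}

\begin{proof}
Suppose $\ga_0(\om)=W+\vp$ and let $\eta\to0$. The $m+1$ bubbles of $W$ diverge from each other, and each has scalar product $\pm X+o(1)$ with $\ga_0(\om)$. So each stays at bounded conformal distance from a bubble of $\ga_0(\om)$, and by counting from exactly one. Taking weak limits, corresponding terms differ by at most $\rho_1+o(1)$ in norm. The local uniqueness of the orthogonal decomposition then gives $\vp=0$, $\al_j=1$, and equality of the bubbles.

Hence an intersection means that $\al_j=1$ and that the negative bubbles of $\ga_0(\om)$ have total weight $\eta$ and centres in $\cK$. As $|b|\to1$ all centres merge, so $|b|$ stays away from $1$. Therefore $\tau=O(\eta)$, the $g_j$ are bounded below, and the weight condition determines $\tau$ transversally. Up to $O(\eta^2)$ in $C^1$, the centres are the images of the $e^{i\theta_j}$ under the dilation. These lie on a circle $(x_3,x_4)=\text{const}$, and it suffices to count the intersections of such configurations with $\cK$.

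If $g\cdot(\{1\}\cup p)$ lies on a circle, then $p$ lies on a line through its barycentre $0$, and the circle is great. So $b=0$, $g\in S^1$, and $p$ is the unique element of $\mathcal P$ on the axis $\R i$. There are $m$ choices for the point labelled $1$, and for each of them the linear constraint on $\theta$ determines $g$.

These $m$ intersections are transversal. Indeed, along a common tangent vector $p$ stays collinear to first order, so the points stay on a great circle to first order. Their normal velocities then have the form $A\cos\theta_j+A'\sin\theta_j$. They are also all equal, hence zero. Only a rotation of $S^1$ remains, and the constraint excludes it. Since $m$ is odd, the lemma follows.
\end{proof}

We fix $\eta=\eta(m)$ as in these lemmas. With a small constant $c_2>0$, to be chosen in Section~\ref{families}, we introduce the penalization
$$
P(u)=c_2\Big(\int(u^+)^6-X-\rho\Big)_+^2 .
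$$
Let $\Gamma$ be the class of continuous maps $\ga$ from a $(2m+3)$-cell to $H^1_0(\Om)$ with the following properties: $J_\la<\sigma+c_1\rho_1^2$ on the image, $J_\la+P\le\sigma+c_1\eta/2$ on the image of the boundary, and the intersection number with $\cL$ is odd.

\begin{proposition}\label{quant}
Let $1-C\sqrt\kappa\le\be\le1$. Let $v$ solve
\begin{equation}\label{jump}
-\De v=\la v+\tfrac34\big(\be(v^+)^5-(v^-)^5\big)
\end{equation}
in $H^1_0(\Om)$, or the same equation without the term $\la v$ in $\cD$. If $0<\int(v^+)^6\le X+2\rho$, then for some integer $k\ge0$
$$
kX-o(\rho)\le\int(v^-)^6\le kX+C\rho .
$$
\end{proposition}

\begin{proposition}\label{test}
Let $m$ be large.

a) There is $\ga\in\Gamma$ with $\max_\ga(J_\la+P)\le\sigma+(\frac\pi2+o(1))\kappa$.

b) Let $Q\in\cD$ be a critical point of $J_0$ with $0<\int(Q^+)^6\le X+2\rho$. Suppose that $J_0(Q)=(k+1)X/3+e$, where $k\le m$ and $0<e\le(\frac\pi2+o(1))\kappa$. Then there is $\ga\in\Gamma$ with $\max_\ga(J_\la+P)<\sigma+e$.
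\end{proposition}

Assuming these two propositions for the moment, we give the

\begin{altproof}{Theorem~\ref{main}}
For $t\in[0,1]$ let $c(t)=\inf_\Gamma\max_\ga(J_\la+tP)$. By Lemma~\ref{link} and Proposition~\ref{test}~a),
$$
\sigma+c_1\eta\le c(t)\le\sigma+\big(\tfrac\pi2+o(1)\big)\kappa .
$$
Since $c$ is nondecreasing, $c'(t)$ exists and is at most $2\kappa$ for some $t\in(0,1)$. For $t'\downarrow t$ choose $\ga\in\Gamma$ with $\max_\ga(J_\la+t'P)\le c(t')+\kappa(t'-t)$. At the points of $\ga$ where $J_\la+tP\ge c(t)-\kappa(t'-t)$ we then have $P\le5\kappa$. Descending deformations near the level $c(t)$ keep such maps in $\Gamma$. The deformation lemma therefore yields a Palais--Smale sequence $u_i$ of $J_\la+tP$ at the level $c(t)$ with $P(u_i)\le6\kappa$.

This sequence is bounded. Let $X^\pm=\lim\int(u_i^\pm)^6$. Then $X^+\le X+\rho+C\sqrt\kappa$, and $u_i$ is a Palais--Smale sequence for \eqref{jump} with
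$$
\be=1-12tc_2(X^+-X-\rho)_+ .
$$
Testing with $u_i$ gives
\begin{equation}\label{count}
X^++X^-=(m+1)X+O(\sqrt\kappa).
\end{equation}
Struwe's decomposition \cite{St1}, whose proof applies unchanged to \eqref{jump}, splits $u_i$ into a solution in $\Om$ and finitely many rescaled solutions in $\cD$. The energy and the numbers $X^\pm$ split accordingly.

By \eqref{sob}, a piece with nonzero positive part contributes at least $X$ to $X^+$. So there is at most one such piece $v$. The other nonzero pieces are negative bubbles, because \eqref{BN} has no positive solution. As $c(t)$ is not a multiple of $X/3$, the piece $v$ is present. Proposition~\ref{quant} and \eqref{count} show that there are exactly $m-k$ other pieces, and that $X^+\le X+o(\rho)$. Hence $\be=1$ and $P(u_i)\to0$.

If $v$ were a solution in $\cD$, Proposition~\ref{test}~b) would apply with $e=c(t)-\sigma$ and contradict the definition of $c(t)$. So $v$ is a solution in $\Om$, and it changes sign. Since $\la<\la_*$, \eqref{sob} gives $X<\int(v^+)^6\le X+\rho$. Letting $m\to\infty$ we obtain infinitely many solutions with the stated behaviour.
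\end{altproof}

\section{The profile of the solutions}\label{profile}

This section contains the proof of Proposition~\ref{quant}. Note that the energy of $v^-$ is not bounded. We write
$$
v_1=\be G_\la(v^+)^5,\qquad v_2=G_\la(v^-)^5,\qquad w=-v=v_2-v_1,
$$
with $G$ in place of $G_\la$ for solutions in $\cD$. By symmetry of the kernel and \eqref{sob},
\begin{equation}\label{A}
\int v_1(w^+)^5=\be\int(v_1-v)(v^+)^5\le C\rho .
\end{equation}
Testing the equation with $v^+$ and using $\la<\la_*$, we see that $v^+$ is asymptotically extremal for the Sobolev inequality. So it is $o(1)$-close in $\cD$ to a bubble.

In $\Om$, let $\xi$ be the centre and $\de$ the width of this bubble. Then $\de=o(d(\xi))$. As $v^+$ is a subsolution, Moser iteration shows that $v^+\le C\de^{-1/2}$, and that $|x-\xi|^{1/2}v^+$ is small where $|x-\xi|/\de$ is large. There the power $1-\epsilon$ of the Green's function, for a slightly larger domain and parameter, is a barrier. So $v^+\le C\de^{1/2-\epsilon}(\de+|x-\xi|)^{\epsilon-1}$ for a small $\epsilon$, and integration gives
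$$
v_1\asymp h:=\sqrt\de\,\min\{1/\de,\ G_\la(\cdot,\xi)\}.
$$
Put $\ell(x)=\min\{d(x),\de+|x-\xi|\}$, so that $h\asymp h(x)$ on $B(x,\ell(x)/2)$.

For solutions in $\cD$ we work on $S^3$ and normalize $v^+\to1$. Then $v^+\le C$ and $v_1\to1$ uniformly, and we put $h=\ell=1$. Rescalings are made in stereographic charts.

\begin{lemma}\label{ratio}
The function $Y(x)=h(x)^{-1}\inf_{B(x,\ell(x)/2)}v_2$ is uniformly bounded.
\end{lemma}

\begin{proof}
On $S^3$ this follows from \eqref{A}. In $\Om$ the maximum principle gives
\begin{equation}\label{comp}
v_2(y)\ge c\,Y(x)h(x)\min\{1,\ \ell(x)G_\la(x,y)\}.
\end{equation}
Let $\xi\to\xi_0$, fix $x_0\in\Om\setminus\{\xi_0\}$, and suppose that $Y(x_0)\to\infty$. By \eqref{comp}, $v_1=o(v_2)$ away from $\xi_0$, up to the boundary. So $w$ is a positive solution there. By Proposition~\ref{LZ} and Lemma~\ref{bdry}, $w/s\to W>0$ with $W=0$ on $\pa\Om\setminus\{\xi_0\}$, and one of two cases occurs. Either $s\to0$, and $W$ solves the linear equation in $\Om\setminus\{\xi_0\}$, possibly with balanced poles. Or $s=1$, and $W$ solves the nonlinear equation there.

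We show that $\xi_0$ is a removable singularity or, in the linear case, possibly one more balanced pole. This is a contradiction, because $\la<\la_1$, $\la\notin\cE$, and there is no positive solution.

\emph{The case $\xi_0\in\Om$.} The superharmonic functions $v_2/s$ are bounded in $L^{5/2}_{loc}$, and $v_1/s\to0$ in $L^2$. Hence the Poho\v{z}aev identities for $v$ on $B(\xi_0,r)$ pass to $W$. In the linear case the poles do not accumulate, by \eqref{sep}, and these identities say that $\xi_0$ is regular or balanced.

In the nonlinear case $W=(1+o(1))\overline W(r)$ as $r=|x-\xi_0|\to0$, where $\overline W$ is the spherical mean \cite[Theorem 1.1]{CGS}. Then $\psi=r^{1/2}\overline W$ is bounded. In the variable $\log r$, the equation and the Poho\v{z}aev identity give
$$
\psi''=\tfrac14\psi\,(1-3\psi^4+o(1)),\qquad\psi'^2=\tfrac14\psi^2(1-\psi^4+o(1)).
$$
So for small $r$ all critical points of $\psi$ are strict maxima. Thus $\psi$ is eventually monotone, its limit is $0$, and $\psi=r^{1/2+o(1)}$. The singularity is removable.

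\emph{The case $\xi_0\in\pa\Om$.} Apply the Poho\v{z}aev identity for the normal translation to $v$ on a small half ball whose spherical boundary avoids the poles. It shows that $\pa_\nu v/s$ is bounded in $L^2$ near $\xi_0$. By Hopf's lemma, the infimum of $W$ on the ball of radius $r/2$ at height $r$ above $\xi_0$ stays bounded as $r\to0$.

We claim that for each small $r$, eventually $r^{1/2}w\le1$ on $\{r/2<|x-\xi_0|<2r\}$. Otherwise a diagonal sequence, rescaled by $r\to0$, blows up and produces a balanced function on $\R^3_+$. Its poles lie in a cone by Lemma~\ref{bdry}. Its normal derivative is square integrable near $0$ by the same Poho\v{z}aev identity. This contradicts Lemma~\ref{half}~(ii). By the claim and Harnack's inequality, $W$ is bounded near $\xi_0$, and the singularity is removable.

We have proved that $Y(x_0)\le C$. If $d(x)\ge\epsilon|x-\xi|$, then $h(x)\ell(x)G_\la(x,x_0)\ge c_\epsilon h(x_0)$, so $Y(x)\le C_\epsilon$ by \eqref{comp}. Hence $Y(x)\to\infty$ is possible only if $d(x)=o(|x-\xi|)$. In that case let $y$ be the boundary point nearest to $x$. Along the normal at $y$, doubling the height changes $Y$ by a bounded factor. So there is a height $r$, with $d(x)=o(r)$ and $r=o(|x-\xi|)$, where $Y\asymp Y(x)^{1/2}$. By \eqref{comp}, $w\ge v_2/2$ in $\Om\cap B(y,2r)$. Lemma~\ref{bdry} and the boundary Harnack inequality give $Y(x)\le CY(x)^{1/2}$, a contradiction.
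\end{proof}

\begin{lemma}\label{cores}
There are disjoint balls $B_j=B(x_j,cr_j)$, $1\le j\le k$, and bubbles $U_j$ centred at $x_j$ and decaying like $q_j/|x-x_j|$, with the following properties.
\begin{itemize}
\item[(i)] $w\le Ch$ outside $\bigcup B_j$.
\item[(ii)] $q_j^2=o(r_j)$ and $q_j\le Cr_jh(x_j)$.
\item[(iii)] $0<w\le CU_j$ in $B_j$, and $w/U_j\to1$ where $|x-x_j|=o(r_j)$.
\item[(iv)] $|w-G(w^51_{B_j})|\le\big(o(1)+C|x-x_j|/r_j\big)q_j/r_j$ in $B_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Where $w(x)>0$, let $r(x)$ be the minimum of $\ell(x)/2$ and the distance to $\{w\le0\}$. Since $v_2$ is superharmonic and equals $v_1$ at the zeros of $w$, Lemma~\ref{ratio} gives
\begin{equation}\label{inf}
\inf_{B(x,r(x)/2)}v_2\le Ch(x).
\end{equation}
With \eqref{A} it follows that $r(x)^3(\inf_{B(x,r(x)/2)}w)^6\le C\rho$.

Call $x$ high if $r(x)^{1/2}w(x)\ge1$. Along any sequence of high points, the function rescaled by $r(x)$ blows up at the origin, and Proposition~\ref{LZ} applies in $B_1$. By a diagonal argument the constants are uniform, and there is no other pole in $B_{20c}$ for a fixed $c>0$. Choose a maximal family of high points with disjoint balls $B(x,2cr(x))$. Let $x_j$ be the nearby maxima and $r_j=r(x_j)$. Every high point lies within $o(r_j)$ of some $x_j$. Harnack's inequality and \eqref{inf} now give (i), while Proposition~\ref{LZ} and \eqref{inf} give (ii) and (iii). Finally, the difference in (iv), rescaled and normalized, converges uniformly to $W-1/|x|=O(|x|)$.
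\end{proof}

\begin{altproof}{Proposition~\ref{quant}}
Put $f=w^51_{B_j}$, $X_j=\int_{B_j}w^6$ and $\epsilon_j=q_j^2/r_j$. By (iii), $X_j\to X$. By (iv) and \eqref{sob},
$$
X_j=\int fGf+o(\epsilon_j)\le X^{-2/3}X_j^{5/3}+o(\epsilon_j),
$$
hence $X_j\ge X-o(\epsilon_j)$. Moreover $|f-(Gf)^5|_{6/5}\le C\epsilon_j$. By nondegeneracy $Gf$ lies within $C\epsilon_j$ of a bubble, so $X_j\le X+C\epsilon_j$. By (ii), $\epsilon_j\le C\int_{B_j}v_1w^5$, and \eqref{A} gives $\sum\epsilon_j\le C\rho$. By (i) and \eqref{A}, the integral of $(w^+)^6$ outside the balls is at most $C\rho$.
\end{altproof}

\section{The location of the negative bubbles}\label{circle}

Let $Q=-w$ be as in Proposition~\ref{test}~b), viewed on $S^3$. By \eqref{A}, $Q\to1$ in $L^2$. After a conformal map close to the identity we may assume $\int Qx=0$. The number of balls in Lemma~\ref{cores} is $k$.

Let $T$ be a large constant. Define the convex functions $F$ and $N$ by $F(0)=N(0)=0$ and
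$$
F'(u)=\max\{u^5,-T^5\},\qquad N'(f)=(T^5+f)^{1/5}\quad(f\ge0).
$$
Young's inequality gives $u^6/6\ge F(u)-uf-N(f)$. Hence for all $V\in\cD$ and $f\ge0$
\begin{equation}\label{young}
J_0(V-Gf)\le\frac12\|V\|^2-\int F(V-Gf)+\int N(f)-\frac12\int fGf ,
\end{equation}
with equality if $u=V-Gf$ satisfies $f=F'(u)-u^5$. We decompose
$$
Q=B-\sum_j\phi_j,\qquad B=GF'(Q),\qquad\phi_j=Gf_j,\qquad f_j=(w^5-T^5)_+1_{B_j}.
$$
From now on $U_j=U_{q_j,z_j}$ is the bubble nearest to $\phi_j$, and
$$
a_j=\int f_j,\qquad M=\sum a_j,\qquad d_{jl}=|z_j-z_l|,\qquad R_j=B-\sum_{l\ne j}\phi_l .
$$
By \eqref{A}, $M\to0$. Lemma~\ref{cores} gives, with constants independent of $T$,
\begin{equation}\label{supp}
f_j\le CU_j^5,\qquad\operatorname{supp}f_j\subset B_j':=B(z_j,Ca_j/T),\qquad d_{jl}\ge c\max\{a_j,a_l\}.
\end{equation}
It also shows that $R_j=\phi_j-w$ is bounded on $B_j'$, with $R_j(z_j)=o(1)$. Hence $|f_j-\phi_j^5|\le CU_j^4$. Since $|U_j^4|_{6/5}\le Cq_j$, nondegeneracy gives $\|\phi_j-U_j\|\le Cq_j$. Together with elliptic estimates this yields
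\begin{equation}\label{close}
\begin{gathered}
a_j=q_j+O(q_j^2),\qquad|f_j-U_{a_j,z_j}^5|_{6/5}\le Ca_j,\qquad\phi_j=(1+o(1))U_j,\\
|\nabla^i\phi_j|\le Ca_j(|x-z_j|+a_j^2)^{-1-i}\qquad(i\le2).
\end{gathered}
\end{equation}

The function $F'(Q)$ is bounded and tends to $1$ in measure, so $B\to1$ in $C^1$. The kernel of $1-5G$ consists of the linear functions. Linearizing $B=GF'(B-\sum\phi_j)$ and using $\int Qx=0$, we get $\|B-1\|\le CM$. In particular $k\ge1$, because $e>0$. Now $R_j(z_j)=o(1)$ reads
\begin{equation}\label{E1}
\sum_{l\ne j}a_l/d_{jl}=1+o(1).
\end{equation}
We have $0\le N(f)-\frac56f^{6/5}\le C\min\{f,f^{1/5}\}$. With \eqref{close} this gives $\int N(f_j)-\frac12\int f_j\phi_j=X/3+o(a_j)$. Also $\frac12\|B\|^2-\int F(Q)=X/3+M+O(M^2)$. Thus \eqref{young} and \eqref{E1} imply
\begin{equation}\label{eM}
e=M/2+o(M),\qquad\hbox{hence}\qquad M\log(2m)\le\pi+o(1).
\end{equation}

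We regard the points $z_j$ as a weighted graph. Let $\mu$ give mass $a_j/M$ to $j$, and let $\nu$ give mass $a_ja_l/(Md_{jl})$ to the ordered pair $(j,l)$, $j\ne l$. By \eqref{E1} both marginals of $\nu$ are $(1+o(1))\mu$. Put
$$
Dg(j,l)=\frac{g_j-g_l}{d_{jl}},\qquad(Lg)_j=\sum_{l\ne j}a_l\frac{g_j-g_l}{d_{jl}^3},
$$
so that $\int Dg\,Dg'\,d\nu=2\int g'Lg\,d\mu$. The norm of $L^2(\mu)$ is written $|\cdot|_\mu$.

\begin{lemma}\label{eigen}
We have $Lz=\frac12z+o(1)$ uniformly. Moreover, for every skew $4\times4$ matrix $K$, the vectors $y_j=Kz_j$ satisfy $|Ly-\frac12y|_\mu=o(|y|_\mu)$.
\end{lemma}

\begin{proof}
We identify skew matrices with Killing fields. For every Killing field $Z$ we have $\int f_jZw=0$, because $f_j$ is a function of $w$ on $B_j$. Also $\int f_jZ\phi_j=0$. Thus
\begin{equation}\label{force}
\int f_j\,ZR_j=0 .
\end{equation}
By \eqref{supp}, \eqref{close} and dominated convergence, $\int f_j(x-z_j)=o(a_j^3)$ and $\int f_j|x-z_j|^2\le Ca_j^5|\log a_j|$. So if a kernel $\mathsf k$ satisfies $|\nabla^i\mathsf k|\le Ad_{jl}^{-i}$ on $B_j'\times B_l'$ for $i\le2$, then
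\begin{equation}\label{mom}
\iint\mathsf k\,f_jf_l=a_ja_l\big(\mathsf k(z_j,z_l)+o(Ad_{jl})\big).
\end{equation}
With \eqref{force}, \eqref{E1} and $\nabla B\to0$, this shows that the tangential part of $(Lz)_j$ is $o(1)$. The normal part is $\frac12+o(1)$ by \eqref{E1}.

For the second claim all errors must be proportional to $y$. Define
$$
K_jx=Kx-(z_j\cdot x)y_j+(y_j\cdot x)z_j,\qquad
\de_j^2=|y_j|^2+\sum_{l\ne j}a_l|y_j-y_l|^2d_{jl}^{-3}.
$$
Then $K_j$ is skew, $K_jz_j=0$, and $|K_j-K_l|\le C(|y_j-y_l|+|y_j|d_{jl})$. By Cauchy--Schwarz, \eqref{supp} and \eqref{E1},
\begin{equation}\label{CS}
\sum_{l\ne j}a_l\frac{|K_j-K_l|}{d_{jl}^i}\le C\de_j\sqrt M,\quad C\de_j,\quad C\frac{\de_j}{a_j}\qquad\hbox{for }i=1,2,3\hbox{ respectively}.
\end{equation}

Let $n_j=a_j\sup_{B_j'}|\nabla K_jR_j|$. The function $K_j\phi_j=K_j(\phi_j-U_j)$ is orthogonal to the kernel of $J_0''(U_j)$. It equals $G(K_jf_j)$, where
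$$
K_jf_j=5w^41_{\{f_j>0\}}(K_j\phi_j-K_jR_j),\qquad|K_jR_j|\le Cn_j|x-z_j|/a_j\ \hbox{ on }B_j'.
$$
The potential here is $o(1)$-close to $5U_j^4$ in $L^{3/2}$, and $\big|U_j^4|x-z_j|\big|_{6/5}\le Ca_j^3$. Nondegeneracy and H\"older's inequality give
\begin{equation}\label{jac}
\|K_j\phi_j\|\le Ca_j^2n_j,\qquad|K_jf_j|_1\le Ca_j^{5/2}n_j,\qquad\int|x-z_j||K_jf_j|\le Ca_j^4n_j .
\end{equation}

Next, $KB=G\big(F''(Q)(KB-\sum K\phi_l)\big)$, where $F''(Q)$ is bounded and tends to $5$ in measure. Since $\int(KQ)x=0$, we obtain
$$
|KB|_4\le C\sum|K\phi_l|_{4/3}\le C\sum a_l(\de_l+n_l).
$$
Moreover $|\nabla K_jB(x)|\le C\int|K_jQ(x')||x-x'|^{-2}$, where
$$
K_jQ=KB+(K_j-K)B-\sum_lK_l\phi_l-\sum_{l\ne j}(K_j-K_l)\phi_l .
$$
We use \eqref{close}, \eqref{CS} with $i=1$, \eqref{jac} and $\int K_lf_l=0$. On $B_j'$ they give
$$
|\nabla K_jB|+\sum_{l\ne j}|\nabla K_l\phi_l|\le\epsilon_j:=o(\de_j)+C\sum_la_l(\de_l+n_l)+CM\sum_{l\ne j}\frac{a_ln_l}{d_{jl}} .
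$$
By \eqref{E1} and Schur's test, $|\epsilon|_\mu=o(|\de|_\mu+|n|_\mu)$. By \eqref{CS} with $i=3$, $n_j\le C\de_j+a_j\epsilon_j$. Hence $|n|_\mu\le C|\de|_\mu$.

Now apply \eqref{force} to the commutator $[Z,K_j]$, where $|Z|\le1$. Since $|\nabla R_j|\le C/a_j$ on $B_j'$,
$$
\Big|\int f_j\,ZK_jR_j\Big|=\Big|\int(K_jf_j)\,ZR_j\Big|\le Ca_j^{3/2}n_j .
$$
Up to $Ca_j\epsilon_j$, the first integral equals $-\sum_{l\ne j}\int f_jZ(K_j-K_l)\phi_l$. We evaluate this by \eqref{mom} and \eqref{CS} with $i=2$, and find
$$
\Big|\sum_{l\ne j}a_l\,K_jz_l\,d_{jl}^{-3}\Big|\le C\epsilon_j+o(\de_j+n_j).
$$
As $z_j\cdot z_l=1-d_{jl}^2/2$, the first claim and \eqref{E1} show that the sum is $-(Ly)_j+\frac12y_j+o(|y_j|)$. So $|Ly-\frac12y|_\mu=o(|\de|_\mu)$. Finally $|\de|_\mu^2=|y|_\mu^2+2\int y\cdot Ly\,d\mu$, whence $|\de|_\mu\le C|y|_\mu$.
\end{proof}

The bound $k\le m$ enters through the next inequality.

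\begin{lemma}\label{nash}
Let $s_j=\mathbf e\cdot z_j$ for a unit vector $\mathbf e$, and let $g\ge0$. Then
$$
\Big(\int g_jg_l(Ds)^2d\nu\Big)^2\le2M\log(2m)\Big(\int g\,d\mu\Big)^2\Big(\int g_j|Dg|\,d\nu+\int g^2d\mu\Big).
$$
In particular $M\ge c\kappa$.
\end{lemma}

\begin{proof}
Order the points so that $s_j$ is nondecreasing. Put $p_j=a_jg_j$, $p=\sum p_j$ and $\mathsf f_{jl}=p_jp_l(s_l-s_j)d_{jl}^{-3}$. Since $|Ls|\le1$, the flux through any cut satisfies
$$
\sum_{j\le i<l}\mathsf f_{jl}\le\frac12\sum_j\Big|\sum_l\mathsf f_{jl}\Big|\le\mathsf F:=\frac M2\Big(\int g_j|Dg|\,d\nu+\int g^2d\mu\Big).
$$
With $t_j=\sum_{i<j}p_i+p_j/2$ it follows that $\sum_{j<l}\mathsf f_{jl}(t_l-t_j)\le\mathsf Fp$. Comparison with an integral and Jensen's inequality give
$$
\sum_{j<l}\frac{p_jp_l}{t_l-t_j}\le\sum_jp_j\log\frac{2p}{p_j}\le p\log(2m),
$$
where indices with $p_j=0$ are omitted. As $\mathsf f_{jl}(s_l-s_j)^2\le p_jp_l$, Cauchy--Schwarz yields
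$$
\Big(\sum_{j<l}\mathsf f_{jl}(s_l-s_j)\Big)^2\le\mathsf Fp^2\log(2m).
$$
This is the asserted inequality. The last claim follows with $g=1$, because $|Dz|=1$.
\end{proof}

We choose coordinates in which $\int z\otimes z\,d\mu$ is diagonal, with nonincreasing entries.

\begin{lemma}\label{limit}
a) The measures $\mu$ converge to $d\theta/2\pi$ on $S^1$, and the line spanned by $Dz$ tends to the tangent of $S^1$ in $\nu$-measure.

b) Suppose $|g|_\mu=1$ and $E(g):=\int\min\{|Dg|^2,|g|_\infty|Dg|\}\,d\nu\le C$. Then along a subsequence $g\mu\rightharpoonup\bar g\,d\theta/2\pi$, where $\int\bar g^2d\theta/2\pi=1$. For smooth $\psi$ depending only on $\theta$ near $S^1$,
$$
\int Dg\,D\psi\,d\nu\to-\int\bar g\,\psi''\,\frac{d\theta}{2\pi}.
$$
\end{lemma}

\begin{proof}
a) On the pairs with $d_{jl}\ge r$ we have $\nu\le(M/r)\,\mu\otimes\mu$, so long edges are negligible. The images of $\nu$ under $(j,l)\mapsto(z_j,\R Dz)$ therefore converge to a $1$-varifold on $S^3$, whose weight $\mu_0$ has mass $1$. Testing $Lz=\frac12z+o(1)$ with tangent fields shows that it is stationary.

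By \eqref{eM}, Lemma~\ref{nash} passes to the limit for smooth $g$, with constant $2\pi$. Cut-off functions give $\mu_0(B_r)^2\le C\mu_0(B_{2r})^3/r$. At $\mu_0$-almost every point there are radii $r\to0$ with $\mu_0(B_{2r})\le16\mu_0(B_r)$. So the density $\vartheta$ is positive almost everywhere, and the varifold is rectifiable by Allard's theorem \cite{Al}.

At a point with a tangent line, let $\mathbf e$ be tangent. Let $g$ approximate, on this line, the indicator function of a segment of length $r\to0$, with $\int g|g'|=1$. We get $(\vartheta r)^2\le2\pi(\vartheta r)^2(\vartheta+o(1))$, that is, $\vartheta\ge1/2\pi$.

The cone over the varifold is stationary in $\R^4$ and has density $1/2\pi$ at the vertex. By the monotonicity formula, it is invariant under translation by any point where the density is at least that of the vertex. Hence it is a plane with constant density. This proves a).

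b) Since $|g|_\infty\ge1$, we have
\begin{equation}\label{L1}
\int(1+|g_j|+|g_l|)|Dg|\,d\nu\le C\big(E(g)+E(g)^{1/2}\big).
\end{equation}
With an additional factor $d_{jl}$ this integral tends to $0$, as one sees by separating long and short edges. In particular $\int(g_j-g_l)^2d\nu\to0$. Lemma~\ref{nash}, applied to $(|g|-t)_+$ and the four coordinates, gives $\int(|g|-t)_+^2d\mu\le C/t+o(1)$. So $g^2$ is uniformly integrable.

Let $\chi\ge1$ be bounded, Lipschitz and strictly increasing, and let $\chi(g)^i\mu\rightharpoonup\chi_i\,d\theta/2\pi$ for $i=1,2$. Take a Lebesgue point of $\chi_1$ and $\chi_2$ which is not an atom of the limit of $|Dg|\nu$. Apply Lemma~\ref{nash} to $\chi(g)$ times the cut-off used in a). In the limit
$$
\Big(\frac{\chi_2}{2\pi}\Big)^2\le2\pi\Big(\frac{\chi_1}{2\pi}\Big)^2\frac{\chi_2}{2\pi},\qquad\hbox{that is,}\qquad\chi_2\le\chi_1^2 .
$$
So the Young measure of $g$ is a Dirac mass almost everywhere, and $\bar g$ has norm $1$.

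Finally, extend $\psi$ homogeneously of degree zero and test $Lz=\frac12z+o(1)$ with $g\nabla\psi$. This gives
$$
\int Dg\,\big(D\psi+O(d_{jl})\big)\,d\nu+\int g_j\,Dz\cdot D\nabla\psi\,d\nu=o(1).
$$
By a), the bounded function $Dz\cdot D\nabla\psi$ tends to $\psi''$ in measure.
\end{proof}

\begin{proposition}\label{planar}
For $m$ large all the points $z_j$ lie on $S^1$. If $\sum a_jv_j=0$ and $|v_j|\le2\pi$, then, with $e_{jl}=a_ja_l/d_{jl}$,
\begin{equation}\label{poin}
\sum a_jv_j^2\le C\Sigma,\qquad\Sigma:=\sum_{j<l}\Sigma_{jl},\qquad\Sigma_{jl}:=e_{jl}\min\{|Dv|^2,|Dv|\}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose the third coordinate $z^{(3)}$ does not vanish identically, and put $g=z^{(3)}/|z^{(3)}|_\mu$. Lemma~\ref{eigen}, with $K$ the rotation of the $(x_3,x_4)$-plane, gives $|Lg-\frac12g|_\mu\to0$. So $E(g)$ is bounded, and Lemma~\ref{limit} yields $\bar g\ne0$ with $-\bar g''=\bar g$. But $\bar g$ is orthogonal to $\cos\theta$ and $\sin\theta$ by the choice of coordinates, a contradiction. Hence $z^{(3)}=z^{(4)}=0$.

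If \eqref{poin} fails, then $g=v/|v|_\mu$ satisfies $E(g)\to0$. By \eqref{L1} and Lemma~\ref{limit}, $\bar g$ is a nonzero constant. This is impossible, since its mean is zero.
\end{proof}

\section{The energy of the test families}\label{families}

In this section we prove Proposition~\ref{test}. We treat b), and obtain a) along the way.

Write $z_j=e^{i\theta_j^*}$. Add $m-k$ further points with $a_j=0$ and label all points cyclically. These are the data for $\ga_0$ and $\cC$. We call $j$ \emph{old} if $a_j>0$, and \emph{raised} if $\hat a_j>\max\{a_j,\eps\}$. Let $\cA$ be the sum of $\hat a_j$ over the raised indices, and put
$$
v_j=\theta_j-\theta_j^*,\qquad\zeta=(\tau-1,b,\al-1),\qquad\mathsf u(b)=\Big(\frac{1-|b|^2}{1+|b|^2}\Big)^{1/2}.
$$

We modify $\ga_0$ so that it passes through $Q$, up to the added bubbles. Let $s=s(\tau,b)\in[0,1]$ be continuous, equal to $1$ for $|\tau-1|+|b|\le\al_*/2$ and to $0$ for $|\tau-1|+|b|\ge\al_*$. For old $j$, start from the density $\al_j(sf_j+(1-s)U_{a_j,z_j}^5)$. Apply the conformal dilation at $z_j$ which multiplies weights by $\tau\hat a_j/a_j$, and then rotate by the angle $v_j$ along $S^1$. Call the result $\tilde f_j$. For the other indices let $\tilde f_j=\al_jU^5_{\tau\hat a_j,e^{i\theta_j}}$. With $V=\al_0V_b$ and $\tilde\phi_j=G\tilde f_j$ we set
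$$
u_\om=\Phi_b(V+\psi),\qquad\psi=s(B-1)-\sum\tilde\phi_j .
$$
Thus $u_\om=\ga_0(\om)$ where $s=0$.

Let $\mathsf n(x,y)=\frac56\big((x+y)^{6/5}-x^{6/5}-y^{6/5}\big)$. We have $N(x+y)\le N(x)+N(y)+\mathsf n(x,y)$, and $\mathsf n$ is subadditive in each variable. So \eqref{young} gives
\begin{equation}\label{H}
J_0(u_\om)\le\cH:=\cB-\cR+\sum_jS_j-\sum_{j<l}W_{jl},
\end{equation}
where
\begin{align*}
\cB&=J_0(V)+s(\al_0-\al_0^5)\int V_b^5(B-1)+\frac{s^2}2\|B-1\|^2+\al_0^5\sum_j\int V_b\tilde f_j,\\
\cR&=\int\big(F(V+\psi)-F(V)-F'(V)\psi\big)\ge0,\\
S_j&=\int N(\tilde f_j)-\frac12\int\tilde f_j\tilde\phi_j,\qquad
W_{jl}=\int\tilde f_j\tilde\phi_l-\int\mathsf n(\tilde f_j,\tilde f_l).
\end{align*}
By \eqref{close} and conformal invariance,
\begin{equation}\label{S}
S_j\le X/3-c(\al_j-1)^2+o(\tau\hat a_j),\qquad
\int V_b\tilde f_j=(1+o(1))\,\al_j\tau\hat a_j\mathsf u(b).
\end{equation}

Let $I_{jl}$ be the scalar product of the bubbles $U_{\tau\hat a_j,e^{i\theta_j}}$ and $U_{\tau\hat a_l,e^{i\theta_l}}$. Then $\int\tilde f_j\tilde\phi_l=(1+o(1))\al_j\al_lI_{jl}$. For $0<y\le x$ we have $\mathsf n(x,y)<x^{1/5}y$. Hence $\mathsf n\le(xy)^{3/5}$, and $\mathsf n\le c_3(x^{1/5}y+xy^{1/5})$ with some $c_3<\frac12$. For small $I_{jl}$ we use the first bound, together with $\int U^3U'^3=o(\langle U,U'\rangle)$ for bubbles with $\langle U,U'\rangle\to0$. Otherwise we use the second bound and \eqref{close}. If $\al_*$ is small, we get
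\begin{equation}\label{W}
W_{jl}\ge cI_{jl},\qquad\hbox{and}\qquad W_{jl}=(1+o(1))\al_j\al_lI_{jl}\quad\hbox{if }I_{jl}\to0 .
\end{equation}

Fix a large absolute constant $C_1$. We call a pair \emph{strong} if $I_{jl}\ge C_1\tau^2e_{jl}$, and \emph{weak} otherwise. Let $\mathcal I$ be the sum of $I_{jl}$ over the strong pairs. Weak pairs consist of old indices. Since $e_{jl}\le2\min\{a_j,a_l\}$ by \eqref{E1}, it follows from \eqref{inter} that
\begin{equation}\label{weak}
|e^{i\theta_j}-e^{i\theta_l}|\ge c\max\{\hat a_j,\hat a_l\}/C_1\quad\hbox{for weak pairs.}
\end{equation}
The constant $T$ is chosen so large that the radii in \eqref{supp} are much smaller than this bound and than $d_{jl}$.

If $j$ is raised, its nearest neighbour $l$ has $\hat a_l\ge\hat a_j$, and $I_{jl}\ge c\,\hat a_j/\bar a$ by \eqref{inter}. This pair is strong, because $\bar a\to0$. Therefore
\begin{equation}\label{raise}
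\cA=o(\mathcal I).
\end{equation}

\begin{lemma}\label{crude}
On $\cC$ we have
$$
\cH\le\sigma-c|\al-1|^2-c\,\mathcal I+M\big(\tau\mathsf u(b)-\tfrac12\tau^2+o(1)\big)+Cm\eps .
$$
If $\tau_0$, $1-b_0$ and $\eps$ are small, then $J_0(u_\om)\le\sigma-c|\al-1|^2+c_1\eta/4$ on $\pa\cC$. Both statements remain true if $s$ is multiplied by a number in $[0,1]$.
\end{lemma}

\begin{proof}
The function $\Lambda(\theta)=1/(2\sin\frac\theta2)$ satisfies $\Lambda''\ge\Lambda^3$ on $(0,2\pi)$. For old $j<l$ let
$$
t_{jl}=e_{jl}+a_ja_l\Lambda'(\theta_l^*-\theta_j^*)(v_l-v_j)\le a_ja_l\Lambda(\theta_l-\theta_j).
$$
By \eqref{E1} and the first part of Lemma~\ref{eigen}, $\sum t_{jl}=M/2+o(M)$. If $|Dv|>20$, then $z_j$ and $z_l$ are close and, since the cyclic order is preserved, they initially move apart. Hence
\begin{equation}\label{tang}
t_{jl}\le e_{jl}(C-c|Dv|).
\end{equation}
So \eqref{W} gives $W_{jl}\ge\tau^2t_{jl}+cI_{jl}$ for strong pairs, where $t_{jl}=0$ if an index is not old. For weak pairs, \eqref{W}, \eqref{weak} and \eqref{inter} give
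$$
W_{jl}\ge\tau^2t_{jl}-(o(1)+C|\al-1|)e_{jl}.
$$
The first claim follows from \eqref{S}, \eqref{raise} and $\|B-1\|\le CM$.

It implies the second claim on the faces $|\al_j-1|=\al_*$ and $\tau=3$, and on the faces where two points collide, since there $\mathcal I\ge c$. On the faces $\tau=\tau_0$ and $|b|=b_0$ we have $s=0$, and we may use \eqref{H} with $T=0$. This gives $J_0(u_\om)\le\sigma-c|\al-1|^2+Cm\tau\mathsf u(b)$.
\end{proof}

The error $o(M)$ is too large for our purpose. It has to be removed near $Q$.

\begin{lemma}\label{fine}
Let $\Theta=|\zeta|^2+\sum_{j\ \rm old}v_j^2+\cA$. There is $c_Q>0$, depending on $Q$ and $m$ but not on $\eps$, such that on $\cC$
$$
J_0(u_\om)\le\sigma+e-c|\al-1|^2-c_Q\Theta+Cm\eps .
$$
\end{lemma}

\begin{proof}
Where $s<1$ we have $\tau\mathsf u(b)-\frac12\tau^2\le\frac12-c$, and the claim follows from Lemma~\ref{crude} and \eqref{eM}. So let $s=1$.

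Denote by $\cH^0(\zeta,v)$, $\cR^0$, $W^0_{jl}$ the above quantities formed with the old indices only and with $\hat a_j=a_j$. Near $(0,0)$ the function $\cH^0$ is of class $C^1$. It majorizes $J_0$ along a $C^1$ family through the critical point $Q$, with equality at $Q$. Hence
\begin{equation}\label{crit}
\cH^0(0,0)=J_0(Q),\qquad\nabla\cH^0(0,0)=0 .
\end{equation}

\emph{Step 1: dependence on $\zeta$.} Let $v=0$. The supports are far apart compared with their size. Thus, with errors small in $C^2$ as functions of $(\tau,b)$,
$$
\int V_b\tilde f_j=\al_ja_j(\tau\mathsf u(b)+o(1)),\qquad W^0_{jl}=\al_j\al_le_{jl}(\tau^2+o(1)).
$$
Up to $O(a_j^3)$ in $C^2$, the term $S_j$ depends only on $\al_j$ and is uniformly concave. So is $J_0(V)$ in $\al_0$.

On the relevant range $F''$ is bounded, and
$$
|F''(V+\psi)-F''(V)|\le C|\psi|,\qquad|F''(V+\psi)-F''(V)-F'''(V)\psi|\le C\psi^2 .
$$
In directions of sup norm $1$, the function $\psi$ and its first two $\zeta$-derivatives are bounded by $C\Psi$, where $\Psi=|B-1|+\sum U_j$. Since $|\Psi|_2\le CM$, the second derivatives of $\cR^0$ are $O(M^2)$. The Hessian of $\tau\mathsf u(b)-\frac12\tau^2$ at $(1,0)$ is negative definite. So Taylor's formula and \eqref{crit} give
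\begin{equation}\label{step1}
\cH^0(\zeta,0)\le J_0(Q)-c|\al-1|^2-cM(|\tau-1|^2+|b|^2).
\end{equation}

\emph{Step 2: the term linear in $v$.} Only $\cR^0$ and the $W^0_{jl}$ depend on $v$, because $V_b$ is invariant under the rotations along $S^1$. At $v=0$ we have
$$
\pa_{v_j}\cR^0=\int\big(F'(V+\psi)-F'(V)\big)\pa_\theta\tilde\phi_j .
$$
This expression and its $\zeta$-derivative are bounded by $C\int\Psi\,a_j(|x-z_j|+a_j^2)^{-2}=o(a_j)$. Here we used $\sum_la_ld_{jl}^{-1/2}\le C\sqrt M$. Moreover
$$
|\pa_vW^0_{jl}(\zeta,0)v-\tau^2\pa_vW^0_{jl}(0,0)v|\le\big(o(|\tau-1|)+C|\al-1|_\infty\big)e_{jl}|Dv| .
$$
By \eqref{poin}, $\sum a_j|v_j|+\sum e_{jl}|Dv|\le C(\Sigma+\sqrt{M\Sigma})$. Subtracting $\tau^2\pa_v\cH^0(0,0)v=0$, we obtain
\begin{equation}\label{step2}
|\pa_v\cH^0(\zeta,0)v|\le\big(o(|\zeta|_\infty)+C|\al-1|_\infty\big)(\Sigma+\sqrt{M\Sigma}).
\end{equation}

\emph{Step 3: the remainder of $\cR^0$.} Integration by parts in $\theta$ gives, with $F''=F''(V+\psi)$,
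$$
\frac{d^2}{dt^2}\cR^0(\zeta,tv)=\sum_jv_j^2\int F''\,\pa_\theta B\,\pa_\theta\tilde\phi_j-\sum_{j<l}(v_j-v_l)^2\int F''\,\pa_\theta\tilde\phi_j\,\pa_\theta\tilde\phi_l .
$$
The first integral is $o(a_j)$. By concavity of $1/\Lambda$, the two centres have distance at least $(1-t)d_{jl}$ at time $t$. So the second integral is at most $Ce_{jl}/(1-t)$ in absolute value. Separating the pairs with $d_{jl}\le r$ from the others, we have
$$
\sum e_{jl}(v_j-v_l)^2\le Cr\Sigma+CMr^{-1}\sum a_jv_j^2 .
$$
With $r=\sqrt M$ and \eqref{poin} we conclude that
\begin{equation}\label{step3}
\cR^0(\zeta,v)\ge\cR^0(\zeta,0)+\pa_v\cR^0(\zeta,0)v-o(\Sigma).
\end{equation}

\emph{Step 4: the pair terms.} For old $j<l$ put $t'_{jl}=W^0_{jl}(\zeta,0)+\pa_vW^0_{jl}(\zeta,0)v$. These numbers also satisfy \eqref{tang}. For strong pairs, \eqref{W} and the choice of $C_1$ give
$$
W_{jl}\ge t'_{jl}+c\Sigma_{jl}+cI_{jl}.
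$$
For weak pairs the supports stay far apart along the path $tv$, by \eqref{weak} and the concavity of $1/\Lambda$. Therefore
$$
\frac{d^2}{dt^2}W^0_{jl}(\zeta,tv)\ge\frac{c\,a_ja_l(v_j-v_l)^2}{(d_{jl}+t|v_j-v_l|)^3},
$$
and integration gives $W^0_{jl}(\zeta,v)\ge t'_{jl}+c\Sigma_{jl}$. If an index of a weak pair is raised, then $W_{jl}\ge W^0_{jl}(\zeta,v)-o(e_{jl})$ by \eqref{W} and \eqref{inter}. By \eqref{E1} these losses add up to $o(\cA)$.

\emph{Conclusion.} Since $F'$ is bounded on the relevant range, raising the weights and adding the new points increases $\cB-\cR+\sum S_j$ by at most
$$
(m-k)X/3-c\sum_{a_j=0}(\al_j-1)^2+C(\cA+m\eps).
$$
We add \eqref{step1}, \eqref{step2}, \eqref{step3} and Step 4. For $\al_*$ small the right-hand side of \eqref{step2} is absorbed, and so is $C\cA$, by \eqref{raise}. Thus
$$
\cH\le\sigma+e-c\big(|\al-1|^2+M|\tau-1|^2+M|b|^2+\Sigma+\cA\big)+Cm\eps .
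$$
In view of \eqref{poin} this proves the lemma.
\end{proof}

It remains to move the family into $\Om$. This is the only place where the strict inequality $\la>0$ is essential.

\begin{altproof}{Proposition~\ref{test}}
b) The zero set of $Q$ separates $S^3$, so it contains a point outside $S^1$. We rotate this point to the pole of the stereographic projection and regard $f_\om=u_\om^5$ as a function on $\R^3$. We may assume $0\in\Om$. With a continuous function $\de=\de(b)>0$ to be chosen, set
$$
\ga(\om)=G_\la\big(1_\Om\,\de^{-5/2}f_\om(\cdot/\de)\big).
$$
Young's inequality gives
\begin{equation}\label{dual}
J_\la(G_\la f)\le\frac56\int|f|^{6/5}-\frac12\int fG_\la f,\qquad
\frac56\int u^6-\frac12\int u^5Gu^5\le J_0(u).
\end{equation}
Let $\widetilde H(x,y)=|x-y|^{-1}-G_\la(x,y)$, where $G_\la$ is extended by zero. Then
$$
J_\la(\ga(\om))\le J_0(u_\om)+\mathcal T,\qquad\mathcal T=\frac\de2\iint\widetilde H(\de x,\de y)f_\om(x)f_\om(y).
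$$
For fixed $\eps$ the $f_\om$ form a compact set in $L^{6/5}$, so $\mathcal T\to0$ uniformly as $\de\to0$. By \eqref{sob} and $V+\psi\le V+|B-1|$, we have $\int(\ga^+)^6\le\al_0^{30}X+CM$. Since $M=o(\rho)$, it follows that $P(\ga)\le Cc_2(\al_0-1)^2$. We fix $c_2$ so small that this is absorbed in Lemmas~\ref{crude} and~\ref{fine}.

Choose $b_1>0$ so small that for $|b|\le b_1$ the negative bubbles of $u_\om$ stay away from the pole. For these $b$, with constants independent of $\eps$,
$$
|f_\om(x)|\le C_Q|x|^{-5}\ \hbox{ for large }|x|,\qquad\int(1+|x|)|f_\om-Q^5|\le C_Q\sqrt{\Theta+\eps}.
$$
Because $Q$ vanishes at the pole, $\int_{\R^3}Q^5=0$. The kernel $|x-y|$ is strictly negative definite on functions of mean zero, so
$$
A_Q:=-\iint|x-y|\,Q^5(x)Q^5(y)>0 .
$$
Near the origin, for some vector $\mathbf p$,
$$
\widetilde H(x,y)=H_\la(0,0)+\mathbf p\cdot(x+y)+\frac\la2|x-y|+O(|x|^2+|y|^2).
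$$
Hence, for $|b|\le b_1$ and as $\de\to0$, uniformly in $\eps$,
$$
\mathcal T\le C_Q\de(\Theta+\eps)+C_Q\de^2\sqrt{\Theta+\eps}-\frac\la4A_Q\de^2+o(\de^2).
$$
By Lemma~\ref{fine} there is $\de_1>0$, independent of $\eps$, such that for $\de\le\de_1$ and $|b|\le b_1$
$$
(J_\la+P)(\ga(\om))\le\sigma+e-\frac{c_Q}2\Theta-\frac\la8A_Q\de^2+C_Q\eps .
$$
Now choose $\eps$ small. Then let $\de(b)\le\de_1$ be equal to $\de_1$ for $|b|\le b_1/2$ and sufficiently small for $|b|\ge b_1$. Since $\Theta\ge|b|^2$, we obtain $\max_\ga(J_\la+P)<\sigma+e$.

We finally check that $\ga\in\Gamma$. The two energy conditions follow from Lemma~\ref{crude}, provided $\de_1$ is small. We join $\ga_0$ to $\ga$ in four steps.
\begin{itemize}
\item[(i)] Switch on $s$, which leads to $u_\om$.
\item[(ii)] Move along the segment from $u_\om$ to $Gu_\om^5$. On it $J_0\le J_0(u_\om)$, by the convexity used in \eqref{dual}.
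\item[(iii)] Rotate and dilate.
\item[(iv)] Move along the segment to $\ga$. Its length in $\cD$ is as small as we wish.
\end{itemize}
Throughout, $J_0<\sigma+c_1\rho_1^2$ on $\cC$ and $J_0<\sigma+c_1\eta$ on $\pa\cC$. By Lemmas~\ref{link} and~\ref{odd}, the intersection number of $\ga$ with $\cL$ is odd.

a) Take $\theta_j^*=2\pi j/m$ and equal weights with $\sum_{l\ne j}a_l/d_{jl}=1$. Then $M=(\pi+o(1))\kappa$, and the tangential part of $Lz$ vanishes by symmetry. With $s\equiv0$ nothing else was used in Lemma~\ref{crude}. So $J_0(\ga_0)\le\sigma-c|\al-1|^2+M/2+o(M)$ for $\eps$ small. Transplanting $\ga_0$ as above, with a small constant $\de$, gives the required element of $\Gamma$.
\end{altproof}

\end{document}
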